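\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbf R}
\newcommand{\bH}{\mathbf H}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Gap theorems for singularities of mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the theorems of Allard, Brakke and White, the density at a singular point of a minimal submanifold or a mean curvature flow exceeds $1$ by an amount depending on the dimension. We prove that this gap is in fact universal: at the first singular time of a mean curvature flow of any dimension and codimension, every singular point has density at least $41/40$. For embedded hypersurfaces we also prove a noncollapsing inequality which requires no sign condition. It implies that the Gaussian mean of $|A|^2$ on a nonflat shrinker is at least $1/2$, with equality only for round spheres and cylinders. Applied to cones, it proves Perdomo's conjecture and shows that the Clifford hypersurfaces are the only embedded minimal hypersurfaces of $S^{m+1}$ of index $m+3$.
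\end{abstract}

\maketitle

\section{Introduction}

The singularities of mean curvature flow are best understood when some Jacobi field along the flow is positive. For mean convex hypersurfaces this is the mean curvature, and the resulting theory is due to White, Huisken--Sinestrari and Haslhofer--Kleiner \cite{White_nature,HS,HK}. For star-shaped hypersurfaces it is Smoczyk's function $F=\ip{x}{\nu}+2tH$ \cite{Smoczyk}. Lin \cite{Lin} combined the positivity of $F$ with Andrews' two-point function \cite{Andrews}, and showed that the singularities of star-shaped flows are modeled on round spheres and cylinders. His motivating question was how much of the theory survives when the mean curvature changes sign.

For arbitrary initial data other singularities do occur. One can still ask how far from flat every singularity has to be, and whether spheres and cylinders are the extreme case. There are two natural ways to measure this.

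The first is the density. The regularity theorems of Allard, Brakke and White \cite{Allard,Brakke,White_reg} say that a singular point has density at least $1+\eps$, where $\eps>0$ depends on the dimension. The explicit gap of Cheng--Li--Yau \cite{CLY} for minimal cones tends to zero as the dimension grows. On the other hand, all spheres and cylinders have density greater than $\sqrt2$. Lower bounds of this size are known for special classes of hypersurfaces, such as closed shrinkers \cite{CIMW}, shrinkers in $\R^3$ \cite{BW}, and topologically nontrivial area-minimizing cones \cite{IW}. To our knowledge, no bound independent of the dimension was known in general.

The second is the curvature. Spheres and cylinders have $|A|^2=\frac12$, and they are the only nonflat shrinking hypersurfaces with $|A|^2\le\frac12$ \emph{everywhere} \cite{LeSesum,CaoLi}; see \cite{LiZhao1,LiZhao2} for recent work on weighted gaps and pinching. For minimal hypersurfaces of $S^{m+1}$ the corresponding statement is Simons' gap theorem. Perdomo \cite{Perdomo1} conjectured that for embedded hypersurfaces it holds for the \emph{mean} of $|A|^2$, and Ge--Li \cite{GeLi} proved a nonsharp version of this.

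In this paper we show that $F$ and the two-point function answer these questions with no sign assumption at all. Section \ref{sec_prelim} fixes the notation. Section \ref{sec_main} contains three main estimates. The local regularity theorem (Theorem \ref{thm_reg}) says that, in every dimension and codimension, a point of Gaussian density less than $41/40$ is regular. The noncollapsing estimate (Theorem \ref{thm_Z}) says that along every closed embedded flow of hypersurfaces
\[
(\partial_t-\Delta+|A|^2)\,\frac1Z\ge0,
\]
where $Z$ is the sum of the reciprocals of the interior and exterior radii. The curvature gap (Theorem \ref{thm_shrinker}) says that a nonflat embedded shrinker satisfies
\[
\int_\Sigma\big(|A|^2-\tfrac12\big)e^{-|x|^2/4}\ge0,
\]
with equality exactly for the singularity models of star-shaped flows. The same sharp constant governs every singularity at the first singular time, whatever the multiplicity of its tangent flows (Theorem \ref{thm_rate}).

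In Section \ref{sec_weak} we apply these estimates to cones. We obtain a volume gap for minimal submanifolds of spheres which is independent of dimension and codimension (Theorem \ref{thm_volume}), and hence a universal density gap for stationary varifolds and Brakke flows (Theorem \ref{thm_weak}). Finally we prove Perdomo's conjecture (Theorem \ref{thm_perdomo}), and extend Urbano's index theorem \cite{Urbano} to embedded hypersurfaces of every dimension (Corollary \ref{cor_index}).

The density gap comes from an identity for the Gaussian integral of the difference of $|A|^2$ and a multiple of $|F|^2$, in which all derivative terms cancel and the dimension never appears. One half of it is Struwe's monotonicity formula \cite{Struwe} applied to the Gauss map, and the reduction to bounded curvature follows White \cite{White_reg}. The noncollapsing estimate builds on Brendle's evolution inequality for the inscribed radius \cite{Brendle_inscribed}, which refines \cite{Andrews,ALM}. What we add is that the gradient terms from the two sides combine into one which no longer involves the curvature. The idea of testing with the logarithm of a separation function comes from Bamler--Kleiner \cite{BK}. The curvature gaps are sharp, but the constant $41/40$ is surely not: we do not obtain the optimal density bound conjectured in \cite{CIMW}.

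\section{Preliminaries}\label{sec_prelim}

\subsection{Notation and terminology}
A \emph{flow} is a smooth family $M_t$ of properly immersed $n$-dimensional submanifolds of $\R^N$ moving with velocity equal to the mean curvature vector $\bH$. We write $\Box=\partial_t-\Delta$, with the time derivative taken along the normal motion. The second fundamental form is $A$, and $A_\xi=\ip{A}{\xi}$ for a normal vector $\xi$. The flow has \emph{bounded area ratios} if $|M_t\cap B(x,r)|\le Cr^n$ for all $x,r,t$. Parabolic balls are denoted by $P(x,t,r)=B(x,r)\times(t-r^2,t]$.

Given a space-time point $X=(x_0,t_0)$, we put $\tau=t_0-t$ and
\[
\rho=(4\pi\tau)^{-n/2}e^{-|x-x_0|^2/4\tau},\qquad F=(x-x_0)^\perp+2\tau\bH .
\]
For hypersurfaces, $F$ is Smoczyk's function centered at $X$, times the unit normal. We set $\Theta(X,\tau)=\int_{M_t}\rho$, and call $\Theta(X)=\lim_{\tau\to0}\Theta(X,\tau)$ the \emph{Gaussian density}. If the flow is defined for $t<T$, then $(x_0,T)$ is \emph{singular} if $|A|$ is unbounded in every $P(x_0,T,r)$.

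A \emph{shrinker} is a connected, properly immersed submanifold $\Sigma$ with $\bH+\frac12x^\perp=0$. It has bounded area ratios \cite{DingXin}, and $\sqrt{-t}\,\Sigma$ is a flow. We write
\[
w=(4\pi)^{-n/2}e^{-|x|^2/4},\qquad \mathcal L=\Delta-\tfrac12\nabla_{x^T}.
\]
The \emph{entropy} of $\Sigma$ is $\int_\Sigma w$, the density of this flow at $(0,0)$.

\subsection{Evolution equations and the two-point function}
Huisken's monotonicity formula \cite{Huisken}, in its weighted form \cite{Ecker}, reads
\begin{equation}\label{eq_mono}
\frac d{dt}\int_{M_t}g\,\rho=\int_{M_t}\Big(\Box g-\frac{|F|^2}{4\tau^2}\,g\Big)\rho .
\end{equation}
In every dimension and codimension, Simons' identity and the matrix inequality of Li--Li \cite{LiLi} give
\begin{equation}\label{eq_simons}
\Box|A|^2\le3|A|^4 .
\end{equation}

For a hypersurface with a chosen unit normal $\nu$, we identify $A$ with $A_\nu$ and denote its eigenvalues by $\kappa_i$. Then
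\begin{equation}\label{eq_basic}
\Box x=0,\qquad\Box\nu=|A|^2\nu,\qquad(\nabla_t-\Delta)A=|A|^2A,
\end{equation}
where $\nabla_t$ is the time derivative compatible with the metric.

\begin{definition}[{cf. \cite{Andrews}}]
For a properly embedded hypersurface $M\subset\R^{n+1}$, let
\[
k(x,y)=\frac{2\ip{y-x}{\nu(x)}}{|y-x|^2},\qquad
\mu_\pm(x)=\max\Big\{0,\ \sup_{y\in M\setminus\{x\}}\pm k(x,y)\Big\},
\]
and $Z=\mu_++\mu_-$.
\end{definition}

Thus $1/\mu_\pm$ are the radii of the largest open balls which are tangent to $M$ at $x$, on either side, and are disjoint from $M$. We have $-\mu_-\le\kappa_i\le\mu_+$. Moreover $Z>0$ everywhere, unless $M$ lies in a hyperplane.

\section{Main estimates and consequences}\label{sec_main}

\subsection{Local regularity theorem}
Our first estimate holds in any dimension and codimension.

\begin{theorem}[Local regularity]\label{thm_reg}
Let $\{M_t\}_{t\in[0,T)}$ be a flow in $\R^N$ with bounded area ratios. If $\Theta(x_0,T)<\frac{41}{40}$, then $(x_0,T)$ is not singular.
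\end{theorem}

Since $(0,0)$ is singular for the flow of a nonflat shrinker, we obtain:

\begin{corollary}[Entropy gap]\label{cor_entropy}
Every nonflat shrinker, of any dimension and codimension, has entropy at least $\frac{41}{40}$.
\end{corollary}

We call a flow $\{M_t\}_{t\le0}$ \emph{admissible} if either
\begin{enumerate}
\item[(a)] it has bounded curvature and bounded area ratios, or
\item[(b)] it is the static cone over a closed minimal submanifold of the unit sphere, and $n\ge8$.
\end{enumerate}
Case (b) will be used in Section \ref{sec_weak}. For an admissible flow and a point $X=(x_0,0)$, set
\[
a(\tau)=\tau\int_{M_t}|A|^2\rho,\qquad b(\tau)=\int_{M_t}\frac{|F|^2}{4\tau}\,\rho .
\]

\begin{lemma}\label{lem_identity}
For an admissible flow,
\[
\tau\,\frac d{d\tau}(a-b)\le b+\int_{M_t}\Big(\tau|F||A|^3+\tfrac94\tau^2|A|^4\Big)\rho .
\]
\end{lemma}

\begin{proof}
Consider the rescaled flow $N_s=\tau^{-1/2}(M_t-x_0)$, $s=-\log\tau$. In this proof $x$, $A$ and $\bH$ refer to $N_s$. Its normal velocity is $\psi=\bH+\frac12x^\perp$, which corresponds to $F/(2\sqrt\tau)$. Hence $a=\int|A|^2w$ and $b=\int|\psi|^2w$. The standard formulas for a normal variation give
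\begin{align*}
\partial_s(w\,d\mu)&=-|\psi|^2w\,d\mu,\\
\partial_s|A|^2&=2\ip{A_{ij}}{\nabla_i\nabla_j\psi}+2Q,\qquad Q:=\ip{\psi}{A_{ij}}\ip{A_{il}}{A_{jl}},\\
\partial_s|\psi|^2&=2\ip{\psi}{\mathcal L\psi}+2|A_\psi|^2+|\psi|^2 ,
\end{align*}
where $\nabla$ is the normal connection. By the Codazzi equation and $\nabla_jx^\perp=-A(x^T,e_j)$,
\[
\nabla_i(wA_{ij})=w\big(\nabla_j\bH-\tfrac12A(x^T,e_j)\big)=w\,\nabla_j\psi .
\]
Integrating by parts, we find
\begin{align*}
\frac{da}{ds}&=\int\big(-2|\nabla\psi|^2+2Q-|\psi|^2|A|^2\big)w,\\
\frac{db}{ds}&=\int\big(-2|\nabla\psi|^2+2|A_\psi|^2+|\psi|^2-|\psi|^4\big)w .
\end{align*}
The gradient terms cancel in the difference:
\begin{equation}\label{eq_identity}
\tau\frac d{d\tau}(a-b)=b+\int\big(-2Q+|\psi|^2|A|^2+2|A_\psi|^2-|\psi|^4\big)w .
\end{equation}
Now $|Q|\le|\psi||A|^3$ and $|A_\psi|\le|\psi||A|$, while $3|\psi|^2|A|^2-|\psi|^4\le\frac94|A|^4$. Undoing the rescaling gives the stated inequality.

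It remains to justify the integrations by parts. In case (a) all derivatives of $A$ are bounded by the interior estimates, so all integrands grow polynomially. In case (b) the same is true away from the vertex, and cutting off a ball of radius $\delta$ about the vertex causes errors of size $O(\delta^{n-4})$. For the same reasons \eqref{eq_mono} applies to $g=1$ and $g=|A|^2$.
\end{proof}

\begin{proposition}\label{prop_gap}
Let $\{M_t\}_{t\le0}$ be admissible, and let $X=(x_0,0)$ be a smooth point of the flow at which $|A|=1$. Suppose that
\begin{equation}\label{eq_moments}
\int_{M_t}|A|^{p}\rho\le\theta\qquad\text{for all $t<0$ and }p=0,4,6 .
\end{equation}
Then $\theta>\frac{41}{40}$.
\end{proposition}

\begin{proof}
Put $\eps=\theta-1$. Since $\Theta(X)\ge1$, formula \eqref{eq_mono} with $g=1$ gives
\begin{equation}\label{eq_defect}
\int_0^\infty b(\tau)\,\frac{d\tau}\tau\le\eps .
\end{equation}
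By \eqref{eq_mono} with $g=|A|^2$ and \eqref{eq_simons}, the time derivative of $\int|A|^2\rho$ is at most $3\theta$. As $|A|(X)=1$, this yields
\begin{equation}\label{eq_lower}
a(\tau)\ge\tau-3\theta\tau^2 .
\end{equation}
On the other hand $a\le\theta\tau$ by \eqref{eq_moments}, and $b\ge0$, so $\limsup_{\tau\to0}(a-b)\le0$. Lemma \ref{lem_identity}, the Cauchy--Schwarz inequality and \eqref{eq_moments} therefore give
\begin{equation}\label{eq_upper}
a(\tau)\le b(\tau)+\int_0^\tau\Big(b(\sigma)+2\sqrt{\theta\sigma^3b(\sigma)}+\tfrac94\theta\sigma^2\Big)\frac{d\sigma}\sigma .
\end{equation}

Multiply \eqref{eq_lower} and \eqref{eq_upper} by $\lambda e^{-\lambda\tau}$, where $\lambda>0$, and integrate over $\tau>0$. The lower bound becomes $\lambda^{-1}-6\theta\lambda^{-2}$. By \eqref{eq_defect}, the terms of the upper bound are estimated by
\begin{align*}
\int_0^\infty(1+\lambda\tau)e^{-\lambda\tau}\,b\,\frac{d\tau}\tau&\le\eps,\\
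2\int_0^\infty\sqrt{\theta\tau^3b}\;e^{-\lambda\tau}\frac{d\tau}\tau&\le2\sqrt{\theta\eps}\Big(\int_0^\infty\tau^2e^{-2\lambda\tau}d\tau\Big)^{1/2}=\sqrt{\frac{\theta\eps}{\lambda^3}},\\
\frac94\theta\int_0^\infty\tau e^{-\lambda\tau}d\tau&=\frac{9\theta}{4\lambda^2}.
\end{align*}
Hence
\[
\frac1\lambda-\frac{33\,\theta}{4\lambda^2}\le\eps+\sqrt{\frac{\theta\eps}{\lambda^3}} .
\]
Take $\lambda=16$. If $\eps\le\frac1{40}$, the left side exceeds $0.029$ and the right side is less than $0.028$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_reg}]
Fix $\theta$ with $\Theta(x_0,T)<\theta<\frac{41}{40}$. By monotonicity, and the continuity of the Gaussian integral over a fixed time slice, there is $r>0$ such that $\Theta(Y,\tau)\le\theta$ for all $Y\in P(x_0,T,r)$ and $\tau\le r^2$.

Suppose $(x_0,T)$ is singular, and choose points $X_j\to(x_0,T)$ of the flow with $|A|(X_j)\ge j^3$. Start from $Y=X_j$. As long as $P(Y,j/|A|(Y))$ contains a point with curvature greater than $(1+\frac1j)|A|(Y)$, replace $Y$ by that point. The total displacement is at most $j(j+1)/j^3$ and time does not increase, so the process stops by smoothness. We obtain points $Y_j\to(x_0,T)$ such that $Q_j=|A|(Y_j)\to\infty$, and $|A|\le(1+\frac1j)Q_j$ in $P(Y_j,j/Q_j)$.

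Rescale parabolically by $Q_j$ about $Y_j$. A subsequence converges smoothly to a flow defined for $t\le0$, with $|A|\le1$ everywhere and $|A|(0,0)=1$. All its Gaussian integrals $\Theta(Y,\tau)$ are at most $\theta$. Thus the limit is admissible and satisfies \eqref{eq_moments}, contradicting Proposition \ref{prop_gap}.
\end{proof}

\subsection{Noncollapsing estimate}
For the rest of this section we consider embedded hypersurfaces.

\begin{theorem}[Noncollapsing]\label{thm_Z}
Let $M_t\subset\R^{n+1}$ be a flow of embedded hypersurfaces which is closed, or is the flow of a nonflat shrinker, or is a nonflat static cone with smooth link (with the vertex removed). Then $Z$ is positive, locally Lipschitz, and locally semiconvex on each time slice, and
\begin{equation}\label{eq_Z}
\Box Z\le|A|^2Z-\frac{2|\nabla Z|^2}Z
\end{equation}
almost everywhere. Consequently, in the sense of distributions,
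\[
\Box\log Z\le|A|^2-|\nabla\log Z|^2,\qquad(\Box+|A|^2)\frac1Z\ge0 .
\]
\end{theorem}

\begin{proof}
In a local parametrization $f$, the numerator and denominator of $k(f(p),f(p+\sigma v))$, $|v|=1$, are $\sigma^2$ times smooth functions. So this expression extends smoothly to $\sigma=0$, with value $A(v,v)/g(v,v)$. For $y$ away from $x$, the $x$-derivatives of $k$ are bounded uniformly in $y$. Thus $\mu_\pm$ are locally suprema of functions with uniformly bounded $C^2$ norms, and hence are semiconvex. In the closed case this argument includes the time variable. In the other two cases the dependence on time is given by scaling or is trivial.

\begin{claim}\label{cl_barrier}
Given a point $(x,t)$ of the flow and $v\in T_xM_t$, there is a smooth function $\ell\le\mu_+$ near $(x,t)$, with equality at $(x,t)$, such that at this point
\begin{equation}\label{eq_barrier}
\Box\ell\le|A|^2\ell-4\ip{v}{\nabla\ell}+2\big(\ell|v|^2-A(v,v)\big).
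\end{equation}
\end{claim}

\begin{proof}[Proof of Claim \ref{cl_barrier}]
Let $e_i$ be principal directions at $x$. If $\mu_+(x)=0$, then $A\le0$ at $x$ and we take $\ell=0$. Suppose $\mu_+(x)>0$. Since $k(x,y)\to0$ as $y$ tends to infinity, or to the vertex of a cone, one of the following two cases occurs.

\emph{Case 1: $\mu_+(x)=k(x,y)$ for some $y\ne x$.} This is Brendle's computation \cite{Brendle_inscribed}. Put $L=|y-x|$, $\omega=(y-x)/L$ and $\omega_i=\ip{\omega}{e_i}$. The inscribed ball is tangent to $M_t$ at both $x$ and $y$, so the reflection $R$ in $\omega^\perp$ maps $T_xM_t$ onto $T_yM_t$. Let $y(\cdot)=\exp_y\circ R\circ\exp_x^{-1}$, extended to nearby times along the normal motion, and let $\ell(z)=k(z,y(z))$. The vector $u(z)=y(z)-z$ satisfies
\begin{equation}\label{eq_u}
\tfrac12\ell|u|^2=\ip u\nu
\end{equation}
identically. At the given point,
\[
\Box u=0,\qquad\nabla_iu=-2\omega_i\,\omega,\qquad\nabla_i\nu=-\kappa_ie_i,\qquad\ip\omega\nu=\tfrac12\ell L .
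\]
Differentiating \eqref{eq_u} gives $\nabla_i\ell=(\ell-\kappa_i)\beta_i$, where $\beta_i=2\omega_i/L$. Applying $\Box$ to \eqref{eq_u} and using \eqref{eq_basic} gives
\[
\tfrac12L^2\,\Box\ell+4L\sum_i\omega_i\nabla_i\ell-4\ell\sum_i\omega_i^2=\tfrac12L^2|A|^2\ell-4\sum_i\kappa_i\omega_i^2 ,
\]
that is,
\[
\Box\ell=|A|^2\ell-2\sum_i(\ell-\kappa_i)\beta_i^2 .
\]
The right side of \eqref{eq_barrier} exceeds this by $2\sum_i(\ell-\kappa_i)(v_i-\beta_i)^2\ge0$.

\emph{Case 2: $\mu_+(x)$ is a principal curvature, say $\kappa_1$.} Write $M_t$ as a graph over $T_xM_t$, and let $y$ be the point over $\sigma e_1$. Then $k(x,y)=\kappa_1+\frac13\sigma\nabla_1A_{11}+O(\sigma^2)$. This is at most $\kappa_1$ for both signs of $\sigma$, so $\nabla_1A_{11}=0$.

Put $v'=v-v_1e_1$. Choose a unit tangent field $e$ such that, at the given point, $e=e_1$, $\nabla_1e=v'$, and $\nabla_ie=0$ for $i\ne1$. Let $\ell=A(e,e)$. Then $\nabla_i\ell=\nabla_iA_{11}$, and \eqref{eq_basic} gives
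\[
\Box\ell=|A|^2\ell-4(\nabla_1A)(v',e_1)+2\big(\kappa_1|v'|^2-A(v',v')\big).
\]
By the Codazzi equation, $(\nabla_1A)(v',e_1)=\ip{v'}{\nabla\ell}=\ip v{\nabla\ell}$. Also $\kappa_1|v'|^2-A(v',v')=\ell|v|^2-A(v,v)$. So \eqref{eq_barrier} holds with equality.
\end{proof}

At almost every point, $\mu_\pm$ are differentiable in space-time and twice differentiable in space. At such a point $\mu_+$ has the same first derivatives as $\ell$, and $\Delta\mu_+\ge\Delta\ell$. Hence \eqref{eq_barrier} holds for $\mu_+$. Reversing the normal, it holds for $\mu_-$ with $A$ replaced by $-A$. When we add the two inequalities with the same $v$, the terms $A(v,v)$ cancel:
\[
\Box Z\le|A|^2Z-4\ip v{\nabla Z}+2Z|v|^2 .
\]
The choice $v=\nabla Z/Z$ gives \eqref{eq_Z}. Finally, a smooth increasing function of $Z$ is again locally semiconvex, so its distributional Laplacian is at least its pointwise Laplacian. The remaining assertions follow from the chain rule.
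\end{proof}

\begin{remark}
The noncollapsing estimates of \cite{Andrews,Lin} compare $Z$ with a positive solution of $\Box F=|A|^2F$, and do not use the gradient term in \eqref{eq_Z}. This term makes $1/Z$ a supersolution of a linear equation, so that no comparison function is needed.
\end{remark}

\subsection{Curvature gap}
The next theorem shows that spheres and cylinders have the least curvature among all embedded singularity models.

\begin{theorem}[Curvature gap]\label{thm_shrinker}
Let $\Sigma\subset\R^{n+1}$ be a nonflat embedded shrinker. Then
\[
\int_\Sigma|A|^2w\ge\frac12\int_\Sigma w+\int_\Sigma|\nabla\log Z|^2w .
\]
Moreover, $\int_\Sigma|A|^2w=\frac12\int_\Sigma w$ if and only if $\Sigma$ is a rotation of $S^j(\sqrt{2j})\times\R^{n-j}$ for some $1\le j\le n$.
\end{theorem}

\begin{proof}
Along $\sqrt{-t}\,\Sigma$ we have $\partial_tZ=\frac12Z+\frac12\nabla_{x^T}Z$ at $t=-1$. So by Theorem \ref{thm_Z}, the function $z=\log Z$ satisfies
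\begin{equation}\label{eq_logZ}
\mathcal Lz\ge\tfrac12-|A|^2+|\nabla z|^2
\end{equation}
in the sense of distributions. Testing with $\chi^2w$, where $\chi$ has compact support, gives
\[
\int_\Sigma\Big(|\nabla\chi|^2+\big(|A|^2-\tfrac12\big)\chi^2\Big)w\ge\int_\Sigma|\nabla\chi+\chi\nabla z|^2w .
\]
Let $\chi$ increase to $1$ through cutoff functions with $|\nabla\chi|\le1$. Since $\int_\Sigma w<\infty$, the inequality follows.

If $\int|A|^2w=\frac12\int w$, then $z$ is constant. By \eqref{eq_logZ} we have $|A|^2\ge\frac12$, and hence $|A|^2\equiv\frac12$. Simons' identity $\mathcal L|A|^2=2|\nabla A|^2+|A|^2(1-2|A|^2)$ now gives $\nabla A=0$, so $\Sigma$ is a round sphere or cylinder \cite{Lawson}. The converse is immediate.
\end{proof}

Tangent flows are not known to be smooth or to have multiplicity one in higher dimensions. The same bound nevertheless holds along the flow itself.

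\begin{theorem}[Sharp blowup rate]\label{thm_rate}
Let $\{M_t\}_{t\in[0,T)}$ be a flow of closed embedded hypersurfaces, and let $X=(x_0,T)$ be singular. Then
\[
\liminf_{t_1\to T}\ \frac1{|\log(T-t_1)|}\int_0^{t_1}\!\!\int_{M_t}|A|^2\rho\,dt\ \ge\ \frac12\,\Theta(X).
\]
Equality holds for a shrinking round sphere.
\end{theorem}

\begin{proof}
Let $u=\sqrt\tau\,Z$. This is the function $Z$ of the rescaled flow $N_s$ from the proof of Lemma \ref{lem_identity}. For $\delta>0$, let $g=\log(1+u/\delta^2)\ge0$. By \eqref{eq_Z},
\[
\Box g\le\Big(|A|^2-\frac1{2\tau}\Big)\frac u{\delta^2+u}\le|A|^2-\frac{\mathbf 1_{\{u\ge\delta\}}}{2\tau(1+\delta)} .
\]
Let $m_\delta(s)=\int_{N_s\cap\{Z<\delta\}}w$. Integrating \eqref{eq_mono} and using $\Theta(X,\tau)\ge\Theta(X)$, we obtain
\[
\int_0^{t_1}\!\!\int_{M_t}|A|^2\rho\,dt\ge\frac1{2(1+\delta)}\int_{-\log T}^{-\log(T-t_1)}\big(\Theta(X)-m_\delta(s)\big)\,ds-C_\delta .
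\]
The theorem therefore follows from the next claim.

\begin{claim}\label{cl_flat}
$\displaystyle\lim_{\delta\to0}\ \limsup_{s\to\infty}\int_s^{s+1}m_\delta=0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl_flat}]
Suppose not. Since $\int|\psi|^2w$ is integrable in $s$ and $m_\delta$ is bounded, there are $s_j\to\infty$, $\delta_j\to0$ and $c>0$ such that $m_{\delta_j}(s_j)\ge c$ and $\int_{N_j}|\psi|^2w\to0$, where $N_j=N_{s_j}$. By the area ratio bounds, there is $R$ such that the sets $E_j=N_j\cap\{Z<\delta_j\}\cap B(0,R)$ have area bounded away from zero. By Allard's compactness theorem, a subsequence of the $N_j$ converges to an integral varifold $V$ with $\bH=-\frac12x^\perp$ and Gaussian area $\Theta(X)$.

Two opposite balls of radius $1/\delta_j$ tangent at a point of $E_j$ are disjoint from $N_j$, so $V$ is supported in a hyperplane. By the constancy theorem, $V$ is a hyperplane through the origin with constant multiplicity $\Theta(X)$. We show that this multiplicity is one, which contradicts Theorem \ref{thm_reg}.

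The integrals of $|\bH|$ over $N_j\cap B(0,R+1)$ are bounded. By the Vitali covering lemma and the area ratio bounds, there are $K<\infty$ and points $x_j\in E_j$ such that
\[
\int_{N_j\cap B(x_j,r)}|\bH|\le Kr^n\qquad\text{for all }r\le1 .
\]
Use coordinates $y$ centered at $x_j$ with $\nu(x_j)=e_{n+1}$, and write $B_r=B(x_j,r)$. On $N_j$ we have $|y_{n+1}|\le\delta_j|y|^2$. Testing $\Delta y_{n+1}=\ip\bH{e_{n+1}}$ with $y_{n+1}$ times a squared cutoff function gives
\[
\int_{N_j\cap B_r}|\nabla y_{n+1}|^2\le Cr^{n+2}\qquad(r\le\tfrac12),
\]
with $C$ independent of $j$. Since $|y^\perp|\le|y||\nabla y_{n+1}|+|y_{n+1}|$, it follows that $\int_{N_j\cap B_r}|y^\perp|^2\le Cr^{n+4}$. The monotonicity formula for submanifolds \cite[\S17]{Simon}, summed over dyadic annuli, now yields
\[
\frac{|N_j\cap B_r|}{r^n}\le\omega_n+\int_{N_j\cap B_r}\Big(\frac{|y^\perp|^2}{|y|^{n+2}}+\frac{|\bH|}{|y|^{n-1}}\Big)\le\omega_n+Cr .
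\]
Letting $j\to\infty$ and then $r\to0$ shows that $\Theta(X)\le1$.
\end{proof}

For a round sphere $|A|^2=1/(2\tau)$, which gives the last assertion.
\end{proof}

\section{Minimal cones and weak solutions}\label{sec_weak}

\subsection{Volume gap and consequences}
Cheng--Li--Yau \cite{CLY} proved that for each $m$ there is $c(m)>0$ such that a closed $m$-dimensional minimal submanifold of a unit sphere, if not totally geodesic, has volume at least $(1+c(m))|S^m|$. We show that $c(m)$ need not tend to zero.

\begin{theorem}[Volume gap]\label{thm_volume}
Let $\Sigma^m$ be a closed minimal submanifold immersed in a unit sphere of any dimension. If $m\ge7$ and $\Sigma$ is not totally geodesic, then $|\Sigma|>\frac{41}{40}|S^m|$.
\end{theorem}

\begin{proof}
Let $\theta=|\Sigma|/|S^m|$, and let $C$ be the cone over $\Sigma$, of dimension $n=m+1\ge8$. Suppose $|A_\Sigma|$ attains its maximum $r_0>0$ at $q\in\Sigma$, and put $x_0=r_0q$. On $C$ we have $|A|\le r_0/|x|$, with $|A|(x_0)=1$. By Proposition \ref{prop_gap}, it suffices to verify \eqref{eq_moments}.

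On $\Sigma$, the function $h=\ip xq$ satisfies $\Delta h=-mh$ and $|\nabla h|^2\le1-h^2$. Let $I(\kappa)=\int_\Sigma e^{\kappa h}$. From $\int_\Sigma\Delta e^{\kappa h}=0$ we get
\[
I''+\frac m\kappa I'-I\le0\qquad(\kappa>0).
\]
The corresponding function $I_0$ for a great sphere $S^m$ through $q$ satisfies this with equality. Hence $\kappa^m(I'I_0-II_0')$ is nonincreasing. It vanishes at $\kappa=0$, so $I/I_0$ is nonincreasing, and $I\le\theta I_0$.

Let $\R^n$ be the cone over this great sphere. On the sphere of radius $r$, the kernel $\rho$ is a constant multiple of $e^{\kappa h}$ with $\kappa=rr_0/2\tau$. Integrating in polar coordinates therefore gives
\[
\int_C|A|^p\rho\le\int_C\frac{r_0^p}{|x|^p}\,\rho\le\theta\int_{\R^n}\frac{r_0^p}{|x|^p}\,\rho .
\]
For $0\le p\le6\le n-2$ the function $|x|^{-p}$ is superharmonic on $\R^n$, so the last integral is at most $1$. This proves \eqref{eq_moments}.
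\end{proof}

\begin{theorem}[Universal density gap]\label{thm_weak}
There is an absolute constant $\eps_0>0$ such that the following hold in every dimension and codimension.
\begin{enumerate}
\item[(i)] A stationary integral varifold is smooth near every point of its support at which the density is less than $1+\eps_0$.
\item[(ii)] If an integral Brakke flow has Gaussian density $0<\Theta(X)<1+\eps_0$, then every tangent flow at $X$ is, for negative times, a plane of multiplicity one.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\eps_0=\min\{\frac1{40},c(1),\dots,c(6)\}$. We first show, by induction on the dimension, that every nonzero stationary integral cone of density less than $1+\eps_0$ is a plane of multiplicity one. This is clear in dimension one, since the density is less than $\frac32$.

In higher dimensions, a tangent cone at a point other than the vertex splits off a line, and its density is at most that of the vertex. By induction it is a plane of multiplicity one. So the link is smooth by Allard's theorem \cite{Allard}. By Theorem \ref{thm_volume} and \cite{CLY}, it is a single great sphere. This completes the induction, and (i) follows from Allard's theorem.

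For (ii), let $V$ be the time $-1$ slice of a tangent flow. It is an integral varifold with $\bH=-\frac12x^\perp$ and Gaussian area $\Theta(X)$. By monotonicity its density at every point is at most $\Theta(X)$, so its tangent cones are planes of multiplicity one. By Allard's theorem $V$ is smooth, and by Corollary \ref{cor_entropy} it is flat.
\end{proof}

\subsection{Curvature and index of embedded links}
In this final subsection we apply the noncollapsing estimate to cones. The \emph{Clifford hypersurfaces} of $S^{m+1}$ are the rotations of
\[
S^j\big(\sqrt{j/m}\big)\times S^{m-j}\big(\sqrt{(m-j)/m}\big),\qquad 1\le j\le m-1 .
\]

\begin{theorem}[Perdomo's conjecture]\label{thm_perdomo}
Let $\Sigma^m\subset S^{m+1}$, $m\ge2$, be a closed, connected, embedded minimal hypersurface which is not totally geodesic. Then
\[
\int_\Sigma|A|^2\ge m\,|\Sigma|,
\]
with equality if and only if $\Sigma$ is a Clifford hypersurface.
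\end{theorem}

\begin{proof}
On the cone over $\Sigma$ we have $Z=\zeta/r$, where $r=|x|$ and $\zeta$ is a positive function on $\Sigma$. At $r=1$,
\[
\Delta Z=\Delta_\Sigma\zeta-(m-2)\zeta,\qquad|\nabla Z|^2=\zeta^2+|\nabla_\Sigma\zeta|^2 .
\]
Since the cone is static, Theorem \ref{thm_Z} gives
\begin{equation}\label{eq_sphere}
\Delta_\Sigma\log\zeta\ge m-|A|^2+|\nabla_\Sigma\log\zeta|^2
\end{equation}
in the sense of distributions. Integration over $\Sigma$ proves the inequality.

If equality holds, then $\zeta$ is constant. By \eqref{eq_sphere} we have $|A|^2\ge m$, and hence $|A|^2\equiv m$. This characterizes the Clifford hypersurfaces \cite{CdCK,Lawson}.
\end{proof}

\begin{remark}
For a minimal torus in $S^3$, the Gauss--Bonnet theorem gives $\int|A|^2=2|\Sigma|$. So Theorem \ref{thm_perdomo} contains Brendle's solution of the Lawson conjecture \cite{Brendle_Lawson}, and it fails for immersed tori.
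\end{remark}

Perdomo \cite{Perdomo2} observed that the mean of $|A|^2$ is tied to the Morse index. This gives our last result.

\begin{corollary}[Index]\label{cor_index}
Let $\Sigma$ be as in Theorem \ref{thm_perdomo}. If $\Sigma$ is not a Clifford hypersurface, then its Morse index is at least $m+4$. Thus the Clifford hypersurfaces, which have index $m+3$, are the only embedded ones of that index.
\end{corollary}

\begin{proof}
By a theorem of El Soufi--Ilias \cite{ESI}, on a closed minimal submanifold of dimension $m\ge2$ in a unit sphere, the second eigenvalue of $-\Delta+q$ is at most $m+|\Sigma|^{-1}\int_\Sigma q$ for every continuous $q$. For the Jacobi operator $J=-\Delta-|A|^2-m$, Theorem \ref{thm_perdomo} therefore gives
\[
\lambda_2(J)\le-\frac1{|\Sigma|}\int_\Sigma|A|^2<-m .
\]
The $m+2$ components of $\nu$ are eigenfunctions of $J$ with eigenvalue $-m$. They are linearly independent because $\Sigma$ is not totally geodesic \cite{Simons}. Together with the first two eigenfunctions, they give $m+4$ negative eigenvalues.
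\end{proof}

\end{document}
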